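\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Int}{\operatorname{int}}
\title{Continuous symmetries of exotic spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no exotic $\R^4$, and no exotic $S^3\times\R$, admits a nontrivial smooth circle action. Hence every Lie group acting properly and effectively on such a manifold is discrete, and no Lorentz metric on it is stationary or axisymmetric. Properness cannot be dropped: uncountably many exotic $\R^4$'s carry vacuum solutions of the Einstein equations with a complete, nowhere vanishing Killing field. For negative cosmological constant this field can be causal everywhere and timelike on a dense open set.
\end{abstract}

\section{Introduction}

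Most exact solutions of general relativity were found by imposing a continuous symmetry on a manifold whose smooth structure was taken for granted. The work of Freedman \cite{Fr} and Donaldson \cite{Do} shows that in four dimensions this is a real assumption. There are exotic $\R^4$'s, which have the topology of Euclidean space but a different smooth structure. Brans \cite{Br} conjectured that such a structure can be the source of a gravitational field. One would therefore like to know which symmetries an exotic spacetime can have.

S\l adkowski \cite{Sl} gave an answer for a special family of exotic $\R^4$'s constructed by Taylor \cite{Ta}: a Lie group that acts properly on one of them and preserves a time-orientable Lorentz metric is finite. This rests on Taylor's theorem that if an exotic $\R^4$ has an effective circle action, then its compact subsets embed in homology 4-spheres. Gompf \cite{Go18} slightly enlarged Taylor's family. He also found exotic $\R^4$'s with infinite isometry groups, so that in general one can only hope for discreteness. To our knowledge Taylor's theorem has remained the strongest obstruction to circle actions; see \cite{Go18,Ed}. It says nothing, for example, about the continuum of exotic $\R^4$'s that are open subsets of the standard one \cite{DF}.

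On the Lorentzian side, Chernov and Nemirovski \cite{CN} showed that no exotic $\R^4$ or $S^3\times\R$ is globally hyperbolic. Their argument, combined with a splitting theorem of Harris \cite{Ha}, also excludes stationary metrics without closed timelike curves. Nonproper actions are discussed in \cite{Sl} by means of Kowalsky's theorem \cite{Ko}, and are expected there to require strong gravitational centres. That theorem concerns simple groups only, and it does not decide whether nonproper isometric flows occur.

In this paper we settle the proper case for \emph{all} exotic $\R^4$'s and all exotic $S^3\times\R$'s. The main step is to show that a circle action forces the smooth structure to be standard (Theorem~\ref{circle}). Discreteness of proper symmetry groups follows without field equations or causality conditions (Theorem~\ref{discrete}). We then show that the nonproper case does occur, even in vacuum and even with zero curvature (Theorems~\ref{exist} and~\ref{examples}). Vacuum metrics on certain exotic $\R^4$'s were proposed earlier by Etesi \cite{Et}; the new feature of ours is the complete Killing field.

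\section{General relativity on exotic $\R^4$'s: proper actions}

Manifolds, metrics and actions are $C^\infty$ unless we say otherwise. An \emph{exotic} $\R^4$ or $S^3\times\R$ is a manifold homeomorphic, but not diffeomorphic, to the standard one. An action of a Lie group $G$ is \emph{proper} if $\{g\in G: gC\cap C\neq\emptyset\}$ is compact for every compact set $C$. A Lorentz metric is \emph{stationary} if it has a complete, everywhere timelike Killing field.

We first quote three results. The first is due to Fintushel \cite{Fi} and Pao \cite{Pao}, together with Perelman's proof of the Poincar\'e conjecture \cite{Pe}. For the statement in the smooth category see \cite[Theorem 5.1]{GG} or \cite{GR}.

\begin{theorem}\label{FP}
A smooth homotopy 4-sphere with an effective circle action is diffeomorphic to $S^4$.
\end{theorem}

The second is a consequence of the orbifold theorem \cite[Corollary 1.3]{BLP}. We need it only for cyclic local groups. In that case a \emph{bad} 2-suborbifold is a sphere with one cone point, or with two cone points of different orders.

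\begin{theorem}\label{orb}
A compact connected orientable 3-orbifold that contains no bad 2-suborbifold is the quotient of a compact 3-manifold by a finite group.
\end{theorem}

The third is due to McMillan \cite{Mc}, again together with \cite{Pe}; see \cite{CN}.

\begin{theorem}\label{McM}
If $Y$ is a contractible 3-manifold without boundary, then $Y\times\R$ is diffeomorphic to the standard $\R^4$.
\end{theorem}

We also use the following classical facts.
\begin{itemize}
\item Smith theory \cite[Chapter III]{Bre}. Let $\Z_p$, $p$ prime, act continuously on a manifold. The total mod $p$ \v Cech Betti number of the fixed set is at most that of the manifold. If the manifold is mod $p$ acyclic, so is the fixed set.
\item Dehn's lemma and the sphere theorem \cite[Chapter 4]{He}. Let $Y$ be an orientable 3-manifold. A simple closed curve in $\partial Y$ that is null-homotopic in $Y$ bounds a properly embedded disc. If $N\neq\pi_2(Y)$ is a $\pi_1$-invariant subgroup of $\pi_2(Y)$, then some embedded sphere has its class outside $N$.
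\item Every circle action on $S^3$ is smoothly conjugate to a linear one \cite{Or}.
\end{itemize}

In the next two lemmas $M$ is a smooth manifold homeomorphic to $S^3\times\R$, with an effective circle action and orbit map $\pi:M\to M^*$. As in \cite{Ta}, we describe the singular orbits by Smith theory and then look for invariant hypersurfaces near infinity. The new point is that these can be taken to be 3-spheres.

\begin{lemma}\label{orbits}
One of the following holds.
\begin{enumerate}
\item[(a)] The fixed set is a properly embedded open annulus joining the two ends of $M$, and the action is free elsewhere.
\item[(b)] There is no fixed point, and the points with nontrivial isotropy form a nonempty disjoint union of properly embedded open annuli joining the two ends. The isotropy group is constant on each annulus, and each annulus projects to a line in $M^*$.
\item[(c)] The action is free.
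\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be a prime for which the fixed set $A_p$ of $\Z_p\subset S^1$ is nonempty. The action is effective and preserves orientation, so $A_p$ is a properly embedded submanifold whose components have dimension 0 or 2.

Compactify either end of $M$ by a point $\infty$. The action extends continuously to the resulting topological $\R^4$, so $A_p\cup\{\infty\}$ is connected by Smith theory. A component of $A_p$ not accumulating at $\infty$ would be open and closed in this set. Hence every component accumulates at both ends of $M$, and is a surface with at least two ends. Such a surface has total Betti number at least 2, with equality only for the annulus. Since $M$ has total Betti number 2, the set $A_p$ is a single annulus.

The circle preserves $A_p$. If it acts nontrivially there, the quotient is a connected 1-manifold with two ends. This is a line, so it has no boundary points and all orbits in $A_p$ have the same type. Thus the isotropy group is constant on $A_p$ in every case. In particular, $A_p$ and $A_q$ coincide if they meet. A point with nontrivial isotropy lies in some $A_p$, and a fixed point lies in all of them. This gives the three cases.
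\end{proof}

\begin{lemma}\label{spheres}
Every neighbourhood of either end of $M$ contains an invariant smooth hypersurface that is diffeomorphic to $S^3$ and separates the two ends.
\end{lemma}

\begin{proof}
Let $V$ be a neighbourhood of the end homeomorphic to $S^3\times\R$. Choose it so small that the connected invariant open set $U=S^1\cdot V$ lies in the given neighbourhood. All orbits sufficiently near the end lie in $V$, and every loop in $V$ is null-homotopic in $U$. Put $U^*=\pi(U)$.

Since $M$ is simply connected, a closed connected hypersurface divides it into two components. It separates the ends if some curve from one end to the other crosses it exactly once, transversally. We treat the cases of Lemma~\ref{orbits} in turn.

\emph{Case (a).} Here $M^*$ is an orientable smooth 3-manifold whose boundary is the fixed annulus $A$. Near $A$ the map $\pi$ has the form $(q,z)\mapsto(q,|z|^2)$, with $q\in A$ and $z\in{\bf C}$. Take a simple closed curve $c\subset A\cap V$ that is essential in $A$. It is null-homotopic in $U$, hence in $U^*$. By Dehn's lemma it bounds a smooth properly embedded disc $\Delta\subset U^*$, which we take transverse to the boundary.

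Then $\Sigma=\pi^{-1}(\Delta)$ is a smooth hypersurface. It is $\Delta\times S^1$ with the circles over $\partial\Delta$ collapsed to points, that is, $S^3$. A curve in $A$ that joins the ends and crosses $c$ once shows that $\Sigma$ separates the ends.

\emph{Case (b).} Take an orbit $c\subset V$ with isotropy $\Z_n$, $n>1$. It is null-homotopic in some compact connected invariant 4-dimensional submanifold $P\subset U$. For $P$ one can take a component of a large regular sublevel set of an invariant exhaustion function on $U$. The quotient $O=P/S^1$ is a compact connected orientable 3-orbifold with cyclic local groups.

We claim that $O$ is not covered by a manifold $\tilde O$. If it were, pulling back the Seifert fibration $P\to O$ would give a principal circle bundle $\tilde P\to\tilde O$ and an equivariant covering $\tilde P\to P$. Near $c$ this covering is $S^1\times D^3\to(S^1\times D^3)/\Z_n$. The loop $c$ is traced out by rotation through the angle $2\pi/n$, and the action on $\tilde P$ is free. So the lifts of $c$ would not be closed, which is impossible for a null-homotopic loop.

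By Theorem~\ref{orb}, the interior of $O$ contains a bad sphere $S$. Write its cone orders as $n_1>n_2\geq1$. The order is constant along each singular line of $M^*$, so the line through the cone point of order $n_1$ meets $S$ exactly once. Hence $\Sigma=\pi^{-1}(S)$ separates the ends.

The manifold $\Sigma$ is a union of two solid tori, whose meridians have intersection numbers $\pm n_1$ and $\pm n_2$ with a regular orbit. The meridians are therefore not isotopic, and $\Sigma$ is a lens space with finite cyclic fundamental group.

\emph{Case (c).} Now $\pi$ is a principal circle bundle over an orientable 3-manifold. Let $e$ be its Euler class. The fibre is null-homotopic in $U$, so by the homotopy exact sequence $e:\pi_2(U^*)\to\Z$ is onto. Its kernel is $\pi_1$-invariant. The sphere theorem gives a smooth sphere $S\subset U^*$ with $e(S)\neq0$. (For closed manifolds, compare \cite{Kot}.)

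Again $\Sigma=\pi^{-1}(S)$ is a lens space with finite cyclic fundamental group. If it did not separate the ends, it would bound a compact invariant domain. Then $S$ would bound in $M^*$, contradicting $e(S)\neq0$.

\emph{The lens space is a sphere.} In cases (b) and (c) we finish with Hantzsche's argument \cite{Han}. Adding both ends to $M$ gives a topological $S^4$, which $\Sigma$ divides into compact topological manifolds $X$ and $X'$. By the Mayer--Vietoris sequence, $H_1(\Sigma)\cong H_1(X)\oplus H_1(X')$ and $H_2(X)=0$. Alexander duality and the finiteness of $H_1(X)$ give
\[
H_1(X')\cong H^2(X)\cong\operatorname{Ext}(H_1(X),\Z)\cong H_1(X).
\]
A finite cyclic group of the form $\Gamma\oplus\Gamma$ is trivial. So $\Sigma$ is $S^3$.
\end{proof}

\begin{theorem}\label{circle}
A smooth manifold that is homeomorphic to $\R^4$ or to $S^3\times\R$ and admits a nontrivial circle action is diffeomorphic to the standard $\R^4$ or $S^3\times\R$, respectively.
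\end{theorem}

\begin{proof}
Dividing by the kernel, we may assume that the action is effective.

Suppose first that $M$ is homeomorphic to $S^3\times\R$. Lemma~\ref{spheres} gives disjoint invariant 3-spheres $\Sigma_k$, $k\in\Z$, which separate the ends, are arranged in order, and tend to the two ends as $k\to\pm\infty$. Let $R_k$ be the compact invariant region between $\Sigma_k$ and $\Sigma_{k+1}$.

The actions on the two boundary spheres are conjugate to linear ones. We may therefore attach two 4-balls equivariantly to $R_k$ and obtain a closed smooth manifold $\hat R_k$ with an effective circle action. Topologically $\hat R_k$ is a connected summand of the end compactification $S^4$ of $M$. Hence it is simply connected and has $H_2=0$, so it is a homotopy sphere. By Theorem~\ref{FP} it is diffeomorphic to $S^4$.

Thus $R_k$ is the complement of two disjoint smoothly embedded standard balls in $S^4$. By the disc theorem \cite[Chapter 8]{Hi} it is diffeomorphic to $S^3\times[0,1]$. Matching these product structures one after another gives $M\cong S^3\times\R$.

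Now let $M$ be homeomorphic to $\R^4$. The fixed set of $\Z_2$ is a mod 2 acyclic manifold of dimension 0 or 2, hence a point or a plane. So the circle has a fixed point $o$ in it. Let $\Sigma_0$ be the boundary of a small invariant ball around $o$, and apply the argument above to $M\setminus\{o\}$ with $k\geq0$. It shows that $M$ is this ball with an open collar $S^3\times[0,\infty)$ attached, which is the standard $\R^4$.
\end{proof}

The proof uses neither the smooth Poincar\'e conjecture nor the Schoenflies conjecture in dimension four. We now draw the consequences for gravitation.

\begin{theorem}\label{discrete}
Let $M$ be any exotic $\R^4$ or any exotic $S^3\times\R$.
\begin{enumerate}
\item[(i)] Every Lie group acting properly and effectively on $M$ is discrete. In particular, every Riemannian metric on $M$ has a discrete isometry group.
\item[(ii)] No Lorentz metric on $M$ has a complete timelike conformal Killing field. None is stationary, axisymmetric or spherically symmetric.
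\item[(iii)] The isometries of a Lorentz metric on $M$ that preserve a given timelike line field form a discrete group. In particular, every perfect fluid solution of the Einstein equations on $M$ with $\rho+p$ nowhere zero has a discrete isometry group.
\item[(iv)] A connected Lie group acting effectively on $M$, properly or not, has no nontrivial compact subgroup. In particular, it is not locally isomorphic to $SO(n,1)$ or $SO(n,2)$ with $n\geq3$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) A nontrivial one-parameter subgroup of a Lie group either is closed and isomorphic to $\R$, or has a torus as its closure. Theorem~\ref{circle} excludes the torus. A closed subgroup $\R$ acts properly, and it acts freely because its isotropy groups are compact. So $M$ is a principal $\R$-bundle over a 3-manifold $Y$, and $M\cong Y\times\R$.

If $M$ is contractible, it is then standard by Theorem~\ref{McM}. Otherwise $Y$ is simply connected with $H_3(Y)\neq0$. Hence $Y$ is closed, $Y\cong S^3$ by \cite{Pe}, and $M$ is again standard. The group therefore has dimension zero. Finally, the isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting properly \cite{KN}.

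(ii) A timelike conformal Killing field $K$ of $g$ is a unit Killing field of $\hat g=g/|g(K,K)|$. If it is complete, its flow preserves the Riemannian metric $\hat g+2\hat g(K,\cdot)^2$, contrary to (i). Axial and spherical symmetry both include a circle action.

(iii) Let $\pm n$ be the unit vectors of the line field. The isometries in question preserve the Riemannian metric $g+2g(n,\cdot)^2$, so (i) applies. For a perfect fluid with $\rho+p\neq0$, the fluid velocity spans the only timelike eigenline of the Einstein tensor, and every isometry preserves it.

(iv) A maximal compact subgroup of a connected Lie group is connected, so it contains a circle unless it is trivial. A subalgebra $so(3)$ would generate a nontrivial compact subgroup.
\end{proof}

By Gompf's examples \cite{Go18}, ``discrete'' in (i) cannot be replaced by ``finite''. Completeness is needed in (ii). Indeed, every exotic $\R^4$ is open and parallelizable, so it immerses in Minkowski space \cite{EM} and inherits a flat metric with an incomplete timelike parallel field.

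\section{General relativity on exotic $\R^4$'s: nonproper actions}

We now show that an exotic $\R^4$ can have a continuous Lorentzian symmetry after all. We use the familiar gluing of ingoing and outgoing Eddington--Finkelstein charts \cite{Wa}. Performed along an annulus in a Killing horizon, this gluing turns out to attach a four-dimensional 2-handle. The underlying picture, three 3-manifolds meeting along a surface, is suggested by the spine of a trisection \cite{GK}.

Let $f$ and $b>0$ be smooth functions on an open interval $I\ni r_0$, with $f(r_0)=0$ and $f>0$ for $r>r_0$. Let $a$ be a positive function and $\gamma$ a Riemannian metric on $\R^2$. By a \emph{horizon model} we mean the pair of Lorentz metrics
\begin{align*}
g_{\rm in}&=a(y)\,(-f(r)\,dv^2+2\,dv\,dr)+b(r)\,\gamma,\\
g_{\rm out}&=a(y)\,(-f(r)\,du^2-2\,du\,dr)+b(r)\,\gamma
\end{align*}
on $I\times\R^2\times\R$, where $y\in\R^2$. We replace $r$ by an increasing coordinate $x$ that maps $I$ onto $\R$ and $r_0$ to $0$. On $x>0$ the two metrics are identified by
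\begin{equation}\label{EF}
u=v-\tau(x),\qquad d\tau=2\,dr/f .
\end{equation}
The function $1/\tau'$ extends smoothly across $x=0$ and vanishes there. Hence $\tau(x)\to-\infty$ as $x\to0^+$. We shall use four models.
\begin{enumerate}
\item[(A)] Schwarzschild--(anti-)de Sitter space near its black hole horizon. Here $f=1-2m/r-\Lambda r^2/3$ with $m>0$ and $9\Lambda m^2<1$, $a=1$, $b=r^2$, and $\gamma$ is the metric of an open unit hemisphere.
\item[(B)] Flat space. Here $f=r$, $a=b=1$, and $\gamma$ is Euclidean.
\item[(C)] Anti-de Sitter space. Here $f=r^2$, $a=1+|y|^2$, $b=1$ and $\gamma=|dy|^2-(y\cdot dy)^2/a$. This form arises by writing the points of the unit anti-de Sitter quadric as $(\sqrt a\,\xi,y)$, with $\xi$ in the two-dimensional one.
\item[(D)] The extreme Reissner--Nordstr\"om solution. This is as in (A), but with $f=(1-m/r)^2$.
\end{enumerate}

We need the relative form of the Hirsch--Gromov immersion theorem \cite[Section 7.2]{EM}, in the following special case.

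\begin{theorem}\label{HG}
Let $H$ be a connected open 3-manifold and $J\subset H$ a locally finite union of disjoint smooth compact solid tori. Let $\alpha_0$ be an immersion of a neighbourhood of $J$ into $\R^3$ whose differential extends to a trivialization of $TH$. Then some immersion $H\to\R^3$ agrees with $\alpha_0$ on $J$.
\end{theorem}

Call a connected oriented 4-manifold without boundary an \emph{open 2-handlebody} if it has a proper Morse function to $[0,\infty)$ all of whose critical points have index at most 2.

Let $L$ be a locally finite framed link in an open 3-manifold $H$. Use the framing to identify an open tubular neighbourhood $T$ of $L$ with $\bigsqcup_j S^1\times\R^2$, and put
\[
E(H,L)=\Bigl(H\times(0,1)\ \cup\ T\times\{0\}\Bigr)\ \cup_T\ \bigsqcup_j D^2\times\R^2 .
\]
This is the interior of $H\times[0,1)$ with 2-handles attached along $L\times\{0\}$.

\begin{lemma}\label{normal}
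Every open 2-handlebody $M$ is diffeomorphic to $E(H,L)$ for some connected oriented open 3-manifold $H$ and some locally finite framed link $L\subset H$.
\end{lemma}

\begin{proof}
There is a finite or infinite sequence of compact submanifolds $W_0\subset W_1\subset\cdots$ with $M\cong\bigcup\Int W_n$. Here $W_0$ is a ball, and $W_{n+1}$ is $W_n$ with a collar and one handle $h_n$ of index at most 2 attached. The only difficulty is that infinitely many handles may pile up over the same part of $W_n$. We first rearrange the handles to prevent this.

We construct compact manifolds $X_n=C_0\cup\dots\cup C_n\cong W_n$, together with disjoint unions $Q_n\subset\partial X_n$ of three-dimensional handlebodies. The set $Q_n$ is to contain a neighbourhood of $\partial X_n\cap X_{n-1}$ in $\partial X_n$. It is also to contain the solid torus $\partial X_n\cap h_{n-1}$ if $h_{n-1}$ has index 2. Start with $C_0=W_0$ and $Q_0=\emptyset$.

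Given $X_n$, choose a Heegaard splitting of each boundary component, and write $\partial X_n=V_n\cup V_n'$. A handlebody can be shrunk into a neighbourhood of a graph, and two graphs in a 3-manifold are generically disjoint. After an isotopy of the splitting we may therefore assume $V_n\cap Q_n=\emptyset$. For the same reason we may move the attaching region of $h_n$ off $V_n'$, hence into $\Int V_n$. Put
\[
C_{n+1}=V_n\times[0,1]\ \cup\ h_n ,
\]
with $h_n$ attached in $V_n\times\{1\}$. Glue $V_n\times\{0\}$ to $V_n\subset\partial X_n$ and round the corners.

We have added a partial collar and the handle $h_n$. So $X_{n+1}\cong W_{n+1}$, and the inclusion of $X_n$ corresponds up to isotopy to that of $W_n$. Since $\partial X_{n+1}\cap X_n=V_n'$, we take for $Q_{n+1}$ a slight enlargement of $V_n'$, together with $\partial X_{n+1}\cap h_n$ if $h_n$ has index 2. This completes the induction.

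Each $C_n$ meets only $C_{n-1}$ and $C_{n+1}$. Thus $X=\bigcup X_n$ is a manifold with boundary, and $\Int X=\bigcup\Int X_n$. By the isotopy extension theorem, such an increasing union of interiors depends only on the isotopy classes of the inclusions. Hence $\Int X\cong M$.

Each $C_n$ consists of finitely many 0- and 1-handles and at most one 2-handle, which misses both gluing regions. Insert a further copy of $V_n\times[0,1]$ between $C_n$ and $C_{n+1}$. Relative to its two ends it consists of finitely many 1- and 2-handles, namely the products of the 0- and 1-handles of $V_n$ with the interval. Therefore $X$ is obtained from an oriented thickening $X'$ of a connected locally finite graph by attaching 2-handles along a locally finite framed link in $\partial X'$.

Write $X'=Y\times[0,1]$, where $Y$ is the oriented three-dimensional thickening of the same graph. Then $\partial X'$ is the double of $Y$. Perturb the link off the core graph of $Y\times\{1\}$, and push it away from that graph into $\Int Y\times\{0\}$. This isotopy moves points only between neighbouring handles, so it preserves local finiteness. Take $H=\Int Y$.
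\end{proof}

We next rebuild $E(H,L)$ using only the transition map (\ref{EF}). Choose a locally finite family of disjoint tubular neighbourhoods $N_j=S^1\times(-2,2)^2$ of the components of $L$. Take coordinates $(\theta,x,w)$ on them that induce the given framing and make the map
\begin{equation}\label{tube}
\alpha_0(\theta,x,w)=\bigl(x,\,(3+w)\cos\theta,\,(3+w)\sin\theta\bigr)
\end{equation}
orientation preserving.

Let $D$ be the open disc of radius 3 in the plane, with polar angle $\theta$ and with $x$ equal to the radius minus 2. Let $B_j$ be a copy of $D\times(-1,1)$, with last coordinate $w$. Define $M'$ by gluing $H\times\R$, with last coordinate $v$, to each $B_j\times\R$, with last coordinate $u$, according to
\begin{equation}\label{glue}
(\theta,x,w,v)\sim(\theta,x,w,u),\qquad u=v-\tau(x),\quad 0<x<1,\quad |w|<1 .
\end{equation}

\begin{lemma}\label{handle}
$M'$ is a Hausdorff manifold diffeomorphic to $E(H,L)$.
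\end{lemma}

\begin{proof}
Suppose that a sequence in the $j$th overlap converges in both charts. Its limit in $B_j\times\R$ has $0\leq x<1$ and $|w|<1$. The value $x=0$ is impossible, because $\tau(x)=v-u$ stays bounded. So the graph of the gluing map is closed. The different sets $B_j\times\R$ are disjoint in $M'$, and it follows that $M'$ is Hausdorff.

Cut $M'$ along the hypersurfaces $Z_j=\{x=0\}\subset B_j\times\R$. On one side of $Z_j$ lies the set $\{x\leq0\}\subset B_j\times\R$. It is $D^2\times(-1,1)\times\R$, a copy of $D^2\times\R^2$. What remains is the manifold with boundary $M''=(H\times\R)\cup\bigcup_jZ_j$, which we now identify.

Choose an increasing diffeomorphism $\sigma:(0,1)\to\R$ that equals $\tau$ on some interval $(0,\delta)$ and equals $-\log(1-x)$ near $1$. The function $1/\sigma'$ extends to a smooth function $k$ on $\R$ with compact support in $(-2,2)$. The flow $\phi_t$ of $k(x)\partial_x$ fixes $0$ and satisfies
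\[
\sigma(\phi_t(x))=\sigma(x)+t\qquad(0<x<1).
\]
Let $\chi(w)$ have compact support in $(-2,2)$ and equal $1$ on $[-1,1]$. Let $\Phi_t$ be the flow on $H$ of the field that equals $\chi(w)k(x)\partial_x$ on each $N_j$ and vanishes elsewhere. Then
\[
\Psi(q,v)=\bigl(\Phi_{-v}(q),\ \sigma^{-1}(v)\bigr)
\]
is a diffeomorphism from $H\times\R$ onto $H\times(0,1)$.

On the part of the overlap where $x<\delta$ we have $v=u+\sigma(x)$. In the coordinates of $B_j\times\R$ the map therefore reads
\[
\Psi(\theta,x,w,u)=\bigl((\theta,\ \sigma^{-1}(-u),\ w),\ \phi_u(x)\bigr).
\]
This expression is smooth up to $x=0$. It is a local diffeomorphism of manifolds with boundary there, since $\phi_u(0)=0$ and $\partial_x\phi_u>0$. It maps $Z_j$ bijectively onto $T_j\times\{0\}$, where $T_j=\{0<x<1,\ |w|<1\}\subset N_j$. Hence $\Psi$ extends to a diffeomorphism
\[
M''\longrightarrow H\times(0,1)\ \cup\ \bigcup_jT_j\times\{0\}.
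\]

The set $T_j$ is a tubular neighbourhood of a parallel copy of the $j$th component of $L$. The attaching map $(\theta,w,u)\mapsto(\theta,\sigma^{-1}(-u),w)$ induces the given framing. Gluing the pieces $D^2\times\R^2$ back in thus gives $E(H,L)$.
\end{proof}

\begin{theorem}\label{exist}
Let $M$ be an open 2-handlebody that admits a spin structure, and fix a horizon model. Then $M$ carries a stably causal Lorentz metric $g$ with a complete, nowhere vanishing Killing field $K$, such that $(g,K)$ is everywhere locally isometric to $(g_{\rm in},\partial_v)$ or to $(g_{\rm out},\partial_u)$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{normal} and~\ref{handle} we may take $M=M'$. The gluing (\ref{glue}) commutes with translation of $v$ and $u$. So $K=\partial_v=\partial_u$ is a well defined, complete and nowhere vanishing vector field.

There is an embedding $\beta:B_j\to\R^3$ given by formula (\ref{tube}) for $x>-1$. To obtain it, close off the cylinder of radius 3 by a smooth, nearly hemispherical cap, and take the normal tube of radius 1. We want an immersion $\alpha:H\to\R^3$ that agrees with $\alpha_0$, and hence with $\beta$, on every $T_j$.

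A spin structure on $M'$ restricts to one on $H\times\R$, and so gives one on $H$. Since $H$ has the homotopy type of a 2-complex, this structure is induced by a trivialization $\varepsilon$ of $TH$. The contractible set $B_j\times\R$ has only one spin structure, the one induced by the coframe $(d\beta,du)$. On the overlap $T_j\times\R$, the coframes
\[
(d\beta,\ dv-s\,\tau'(x)\,dx),\qquad 0\leq s\leq1,
\]
join $(d\alpha_0,dv)$ to $(d\beta,du)$. Thus $\varepsilon$ and $d\alpha_0$ induce the same spin structure on $T_j$, and hence on $N_j$.

As $N_j\simeq S^1$ and $\pi_1SO(3)=\Z_2$, the two trivializations are homotopic over $N_j$. We can therefore deform $\varepsilon$ to agree with $d\alpha_0$ near all the solid tori $\{|x|\leq1,\ |w|\leq1\}\subset N_j$. Theorem~\ref{HG} now provides $\alpha$.

Regard $\R^3$ as the $(x,y)$-space of the model, and define
\[
g=(\alpha\times{\rm id})^*g_{\rm in}\ \text{ on }H\times\R,\qquad
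g=(\beta\times{\rm id})^*g_{\rm out}\ \text{ on }B_j\times\R .
\]
On the overlaps $\alpha=\beta$, the first component of this map is $x$, and (\ref{glue}) is the isometry (\ref{EF}). So the two definitions agree, and $K$ is a Killing field of $g$.

For causality, let $\Omega$ be the union of the $(x,v)$-plane and the $(x,u)$-plane, glued over $x>0$ by (\ref{EF}). Give it the metric $-f\,dv^2+2\,dv\,dr=-f\,du^2-2\,du\,dr$. This surface is Hausdorff, noncompact and simply connected, hence a plane. Every Lorentz metric on a plane is stably causal \cite[3.43]{BEE}, so $\Omega$ has a smooth function with timelike gradient. The maps $\alpha\times{\rm id}$ and $\beta\times{\rm id}$ combine into a local isometry from $M$ to $\Omega\times\R^2$ with the model metric. The pull-back of that function has timelike gradient on $M$.
\end{proof}

\begin{theorem}\label{examples}
There are uncountably many pairwise nondiffeomorphic exotic $\R^4$'s, each of which carries stably causal metrics of all the following kinds, with a complete, nowhere vanishing, hypersurface orthogonal Killing field $K$:
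\begin{enumerate}
\item[(i)] for every $\Lambda\in\R$, a solution of ${\rm Ric}=\Lambda g$ with nowhere vanishing Weyl tensor;
\item[(ii)] a flat metric;
\item[(iii)] for every $\Lambda<0$, a solution of ${\rm Ric}=\Lambda g$ for which $K$ is causal everywhere and timelike on a dense open set;
\item[(iv)] a solution of the source-free Einstein--Maxwell equations with $\Lambda=0$ and with $K$ as in (iii).
\end{enumerate}
\end{theorem}

\begin{proof}
Uncountably many exotic $\R^4$'s admit Stein structures \cite{Go98}; see also \cite[Section 3]{Go18}. A Stein surface is an open 2-handlebody by the Andreotti--Frankel theorem \cite[\S7]{Mi}, and a contractible manifold is spin. Apply Theorem~\ref{exist} to the models (A)--(D), rescaling (C) by a constant.

In every model the 1-form dual to $K$ is a multiple of a 1-form on the surface $\Omega$, so $K$ is hypersurface orthogonal. In (C) and (D) we have $g(K,K)=-af\leq0$, with equality only on the hypersurface $r=r_0$. In (D) the Maxwell field $mr^{-2}dv\wedge dr=mr^{-2}du\wedge dr$ pulls back along with the metric.
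\end{proof}

These flows are not proper, as Theorem~\ref{discrete} requires. The mechanism is visible on $\Omega$. The points $(x,v)=(1/n,0)$ and $(x,u)=(1/n,0)$ lie on one orbit, yet they converge to points on two different orbits. For $f=r^2$ this also shows that strong causality does not make the flow of a complete causal Killing field proper. The splitting statement for such fields announced in the preprint \cite{CF} therefore needs a further hypothesis. Our examples do not concern fields that are everywhere timelike or everywhere null.

We can now return to the alternative considered in \cite{Sl}. Let $G$ be the isometry group of a Lorentz metric on an arbitrary exotic $\R^4$.
\begin{itemize}
\item If $G$ acts properly, it is discrete.
\item If $G$ acts nonproperly, it still contains no circle, and the metric is still not stationary. But $G$ can have positive dimension, and this requires no curvature at all.
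\end{itemize}

\section{Conclusions}

The absence of stationary and rotational symmetry is a property of every exotic $\R^4$ and every exotic $S^3\times\R$. For these two topologies, a single such symmetry selects the standard smooth structure. The result on stationarity is sharp: by Theorem~\ref{examples} it fails, even in vacuum with $\Lambda<0$, once the Killing field may become null on a hypersurface.

These results do not prove the Brans conjecture in its original form, which asks for localized exoticness that is the source of an exterior field. We also do not claim that our solutions are geodesically complete. The flat ones cannot be, and none of the solutions on an exotic $\R^4$ is globally hyperbolic \cite{CN}.

Two questions remain. Taylor's manifolds need 3-handles \cite{Ta97}, so Theorem~\ref{exist} does not apply to them, and we do not know whether they admit a nonproper isometric flow. Nor do we know whether the isometry group of a Lorentz metric on an exotic $\R^4$ can have dimension greater than one.

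\end{document}
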